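\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bit}[1]{\textbf{\textit{#1}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hF}{\widehat F}
\newcommand{\fq}{\operatorname{fq}}
\newcommand{\dax}{\operatorname{dax}}
\newcommand{\Dax}{\operatorname{Dax}}

\begin{document}

\title{A 4-dimensional light bulb theorem without embedded duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when concordance implies topological isotopy for $\pi_1$-negligible surfaces, of any genus and with or without boundary, in a $4$-manifold with good fundamental group. We define a Dax invariant of concordances and prove that it is the only obstruction to straightening a concordance. The isotopy classes within a concordance class are then parametrized by an abelian group, and each is obtained by adding self-referential tubes. No embedded dual sphere is needed. In particular, for good groups and in the topological category, we answer Schwartz's question about disks with an arbitrary common dual.
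\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction and Motivation}

This paper concerns the isotopy classification of surfaces in a $4$-manifold $X$ that need not be simply connected. The light bulb theorems address this problem for pairs of surfaces with a \emph{common dual}, an embedded $2$-sphere $G$ with trivial normal bundle that crosses each surface exactly once. The case of spheres is due to Gabai \cite{G1} and Schneiderman--Teichner \cite{ST}. For disks with $G\subset\partial X$, Gabai \cite{G2} found that an invariant going back to Dax \cite{Dax} obstructs isotopy, and he realized it by adding self-referential tubes. Kosanovi\'c and Teichner \cite{KT} showed that this invariant is complete.

Schwartz \cite[Theorem 0.2]{Sch} allowed $G$ to lie in the interior, provided that removing $G$ does not change the fundamental group. She proved that homotopic disks with vanishing Freedman--Quinn invariant then differ by self-referential tubes, and asked what remains true without the assumption on $G$ \cite[Question 4.4]{Sch}. The interior case is also raised in \cite[\S1]{KT}. Self-referential tubes appear again in the classification, by Lin, Wu, Xie and Zhang \cite{LWXZ}, of the surfaces dual to a fiber of $\Sigma\times S^2$. Cha and Kim \cite{CK} carried the theorems for spheres and disks over to the topological category.

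Each of these classifications needs an embedded sphere that is dual to both surfaces at once. The classification up to \emph{concordance} due to Freedman--Quinn \cite{FQ} and Stong \cite{Stong} (see also \cite{Sun,KM}) needs much less. It asks that each surface $F$ be \bit{$\pi_1$-negligible}, meaning that $\pi_1(X-F)\to\pi_1(X)$ is an isomorphism. Equivalently, some \emph{immersed} sphere meets $F$ transversely in one point. We show that this weak hypothesis also suffices for a classification up to topological isotopy, in every genus, when $\pi_1(X)$ is good in the sense of Freedman. The good groups include all finite groups, solvable groups and groups of subexponential growth \cite{FT,KQ}.

For a surface $F\subset X$, let $A(F)$ be the free abelian group on the non-trivial elements of $\pi_1(X)$, taken up to conjugation by the image of $\pi_1(F)$. In Definition \ref{delta} we assign a Dax invariant $\Delta(C)\in A(F)$ to every concordance $C$ starting at $F$.

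\begin{theorem}\label{main}
Let $X$ be a compact, oriented, smooth $4$-manifold with good fundamental group, and let $C\subset X\times I$ be a smooth concordance between $\pi_1$-negligible surfaces $F_0$ and $F_1$. Then $C$ is topologically isotopic to the product $F_0\times I$ if and only if $\Delta(C)=0$.
\end{theorem}

Hudson \cite{Hud} proved that concordance implies isotopy in codimension at least three. For $\pi_1$-negligible surfaces, Theorem \ref{main} measures exactly how this fails in codimension two. Every element $\omega\in A(F)$ is the invariant of a concordance from $F$ to a self-referential surface $F_\omega$, and this leads to a classification. We write $\omega\mapsto\bar\omega$ for the involution induced by $g\mapsto g^{-1}$.

\begin{theorem}\label{class}
Let $X$ be as above and let $F\subset X$ be a $\pi_1$-negligible surface. The values of $\Delta$ on concordances from $F$ to itself form a subgroup $T(F)\subset A(F)$, which contains every $\omega-\bar\omega$. The assignment $\omega\mapsto F_\omega$ induces a bijection
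\[
A(F)/T(F)\;\longrightarrow\;\{\text{$\pi_1$-negligible surfaces concordant to }F\}\,/\,\text{topological isotopy}.
\]
Its inverse sends $F_1$ to the class of $\Delta(C)$, where $C$ is any concordance from $F$ to $F_1$.
\end{theorem}

Thus self-referential tubes account for the whole difference between concordance and topological isotopy. For disks, the result can be phrased using the usual Dax invariant.

\begin{corollary}\label{disks}
Let $X$ be as above and let $D_0,D_1\subset X$ be $\pi_1$-negligible disks with the same boundary.
\begin{enumerate}[\upshape(i)]
\item The disks are topologically isotopic if and only if some concordance between them projects to a homotopy $h$ with $\dax(h)=0$.
\end{enumerate}
Suppose in addition that the disks are homotopic rel boundary, and that some immersed sphere with trivial normal bundle meets $D_0$ transversely in one point.
\begin{enumerate}[\upshape(i)]
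\setcounter{enumi}{1}
\item If $\fq(D_0,D_1)=0$, then $D_1$ is topologically isotopic to a self-referential disk $(D_0)_\omega$ such that $\omega+\bar\omega$ represents $\Dax(D_0,D_1)$.
\item If $\dax(\pi_3(X))=0$, then the disks are topologically isotopic if and only if $\Dax(D_0,D_1)=0$.
\end{enumerate}
\end{corollary}

A disk with a dual is $\pi_1$-negligible. So part (ii) is a topological version of Schwartz's theorem for an \emph{arbitrary} common dual, and it applies equally when no embedded dual exists. When $X$ is simply connected, $A(F)=0$. Together with \cite[Theorem 6.1]{Sun}, Theorem \ref{main} then recovers the known fact that homologous closed surfaces of the same genus with simply connected complements are topologically isotopic \cite{Boy,Sun}, without using the pseudo-isotopy theorem of Perron and Quinn.

These results have limits. The smooth analogue of Theorem \ref{main} is false, because of the exotic surfaces of Fintushel and Stern \cite{FS}. We do not settle the \emph{smooth} form of Schwartz's question (see Question \ref{q}), and we compute $T(F)$ only in special cases. Goodness enters through a single use of the disk embedding theorem; a recent preprint \cite{OAI} announces that this theorem fails for the free group of rank two.

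The proof describes a concordance by two families of compressing disks on one surface. Each family carries its own linking spheres, and these take the place of the light bulb. Section \ref{modify} uses them to show that only the trace of the intersection matrix of the two families matters. Section \ref{convert} removes the intersections when the trace vanishes, and Section \ref{selfsec} deduces the classification. Section \ref{compute}, which depends only on Section \ref{prelim}, identifies the trace with $\Delta$.

The handle theory we use comes from Rourke's proof \cite{Rou} of Hudson's theorem, and the last geometric step follows the proof of the $s$-cobordism theorem in \cite[\S7.1]{FQ}. The invariant $\Delta$ is modeled on the high-dimensional double point invariants of Dax and Hatcher--Quinn \cite{HQ}. Its role is like that of the secondary pseudo-isotopy obstruction of Hatcher and Wagoner \cite{HW}. Defining it by local intersection numbers, with no genericity assumption, follows Cha \cite{Cha}.

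\section{Preliminaries}\label{prelim}

Throughout, $X$ is a compact, connected, oriented, smooth $4$-manifold and $\pi=\pi_1(X)$. A \emph{surface} is compact, connected and oriented, and is smoothly and properly embedded in $X$. Isotopies are ambient and fixed near $\partial X$. We call an isotopy \emph{topological} if it is only required to pass through homeomorphisms.

\subsection{Concordances and their handles}

\begin{definition}
A \bit{topological concordance} from $F_0$ to $F_1$ is an oriented, locally flat submanifold $C\cong F_0\times I$ of $X\times I$, with ends $F_0\times 0$ and $F_1\times 1$, that is vertical near $\partial(X\times I)$. A \bit{concordance} is a smooth one. We write $C\cdot C'$ for $C$ followed by $C'$, and $\bar C$ for $C$ turned upside down.

An \bit{isotopy} of concordances is an ambient isotopy of $X\times I$ that preserves $X\times0$ and $X\times 1$ and is fixed near $\partial X\times I$. The ends are allowed to move.
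\end{definition}

If $\Phi_s$ is such an isotopy and $\phi_s$ is its restriction to $X\times 0$, then $(\phi_s^{-1}\times\mathrm{id})\circ\Phi_s$ fixes the bottom. So a concordance that is isotopic to some product is isotopic to $F_0\times I$ rel bottom, and its two ends are isotopic.

After an isotopy, a concordance is vertical except at finitely many heights, where $3$-dimensional handles are attached inside a level $X\times t$. A $0$-handle is a ball whose boundary becomes a new component of the level surface. A $1$-handle adds a tube, a $2$-handle compresses the surface, and a $3$-handle fills in a sphere. We use the following standard facts about embedded handles in codimension two \cite{Rou,BP}. The operations in (H1)--(H3) preserve the smooth isotopy class of the concordance.

\begin{enumerate}[(H1)]
\item The handles can be put in increasing order of index, with those of equal index disjoint in $X$. Handles that are disjoint in $X$ can be attached in either order.
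\item A handle can be moved by an isotopy of its level that preserves the level surface.
\item A $k$-handle cancels a subsequent $(k+1)$-handle if the cocore of the first and the core of the second meet in $X$ only at one point, where their boundaries cross transversely. Such a pair can also be inserted.
\item A $k$-handle of $C$ contributes a $(k+1)$-handle to the complement of $C$.
\end{enumerate}

When the handles are in order, we call the surface $\hF$ between those of index $1$ and those of index $2$ the \bit{middle level}. It is connected, because $C$ is.

\begin{lemma}\label{middle}
If $F_0$ is $\pi_1$-negligible, then so is the middle level $\hF$.
\end{lemma}

\begin{proof}
A meridian of $C$ is null-homotopic in $(X-F_0)\times 0$, so the complement of $C$ has fundamental group $\pi$. By (H4), applied both upwards and downwards, this complement is built from $X-\hF$ using handles of index at least $3$.
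\end{proof}

\subsection{Caps and linking spheres}

\begin{definition}
A \bit{cap} for a surface $\hF$ is an embedded disk $W$ meeting $\hF$ only in $\partial W$, together with a thickening to a $2$-handle $W\times[-1,1]$ attached to $\hF$. Compressing along it gives a surface $\hF/W$.

Let $W^+$ be a slightly larger disk. A neighborhood of the cap has coordinates $W^+\times[-2,2]\times[-1,1]$ in which $\hF$ is $\partial W\times[-2,2]\times 0$ and the handle is $W\times[-1,1]\times 0$. The \bit{linking sphere} $S(W)$ is the boundary of the $3$-ball
\[
B(W)=W^+\times 0\times[-1,1].
\]
\end{definition}

The sphere $S(W)$ has trivial normal bundle and is disjoint from $\hF$ and from the handle. The ball $B(W)$ is disjoint from $\hF/W$.

\begin{definition}\label{capped}
A \bit{capped form} $(\hF,V,W)$ consists of a surface $\hF$ and two families $V=V_1\sqcup\dots\sqcup V_n$ and $W=W_1\sqcup\dots\sqcup W_n$ of caps, subject to the following conditions.
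\begin{enumerate}
\item The curves $\partial V_i$ and $\partial W_j$ are disjoint for $i\ne j$.
\item The curves $\partial V_i$ and $\partial W_i$ cross at a single point $p_i$, where the two caps leave $\hF$ in different normal directions.
\item The interiors of $V$ and $W$ are transverse.
\end{enumerate}
A capped form describes a concordance from $F_0=\hF/V$ to $F_1=\hF/W$. This concordance has $1$-handles with cocores $V_i$ at height $1/3$, and $2$-handles with cores $W_i$ at height $2/3$.
\end{definition}

We orient the caps so that $\partial V_i\cdot\partial W_i=+1$. Let $T_i\subset\hF$ be a punctured torus neighborhood of $\partial V_i\cup\partial W_i$. Since both curves bound disks, $\pi_1(T_i)\to\pi$ is trivial. The groups $\pi_1(F_0)$ and $\pi_1(\hF)$ therefore have the same image in $\pi$, which we call $H$.

Join a basepoint of $\hF$ to each $p_i$ by a path in $\hF$, called a \emph{whisker}. The \bit{intersection matrix} $\Omega$ has entries
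\[
\Omega_{ij}=\lambda(V_i,W_j)\in\Z[\pi],
\]
the equivariant count of the \emph{interior} intersection points. The loop at such a point runs out along $V_i$ and back along $W_j$. Changing the whisker of $p_i$ conjugates $\Omega_{ii}$ by an element of $H$.

Suppose that $F_0$ is $\pi_1$-negligible. By Lemma \ref{middle}, these numbers may be computed in the exterior of $\hF$. With the evident whiskers,
\begin{equation}\label{dual}
S(W_i)\cap W=\emptyset,\qquad \lambda(V_k,S(W_i))=\pm\delta_{ki},
\end{equation}
and the same holds with $V$ and $W$ exchanged. Indeed, $S(W_i)$ meets $V_i$ once near $p_i$. Its other intersections with $V$ come in oppositely signed pairs, one for each interior point of $V\cap W_i$. The two loops of a pair differ by a meridian of $\hF$, which is trivial.

\subsection{The Dax invariant of a concordance}

Let $F\subset X$ be a surface and let $H\subset\pi$ be the image of $\pi_1(F)$, so that
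\[
A(F)=\Z[\pi]\,/\,\langle\,1,\ g-hgh^{-1}\ :\ g\in\pi,\ h\in H\,\rangle .
\]
Consider a map $c=(f,t)\colon F\times I\to X\times I$ that is the inclusion on $(F\times 0)\cup(\partial F\times I)$ and sends $F\times 1$ into $X\times 1$. Call $c$ \emph{admissible} if the loop $f(z,[u,v])$ is null-homotopic whenever $c(z,u)=c(z,v)$. Every embedding is admissible. Admissibility is a $C^0$-open condition, because $F$ is compact and nearby loops are homotopic.

\begin{definition}\label{delta}
An \bit{inversion} of an admissible map $c$ is a triple $(z,u,v)\in F\times I\times I$ with
\[
u<v,\qquad f(z,u)=f(z,v),\qquad t(z,u)>t(z,v).
\]
Drag the loop $f(z,[u,v])$ back to $F$ along $f(z,[0,u])$. This gives an element of $\pi$ up to conjugation by $H$, called the \bit{label} of the inversion.

For a non-trivial label $g$, let $n_g$ be the intersection number of the map
\[
(z,u,v)\longmapsto \big(f(z,u),f(z,v)\big)
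\]
with the diagonal of $X\times X$, computed near the set of inversions labeled $g$. The \bit{Dax invariant} of $c$ is $\Delta(c)=\sum_g n_g\,g\in A(F)$. Its overall sign is fixed in Lemma \ref{realize}.
\end{definition}

This is well defined. The boundary conditions force inversions to lie in the interior of $F\times I\times I$, and the label is locally constant. A limit of inversions with non-trivial labels has a non-trivial loop. It therefore has $u<v$, and admissibility gives $t(z,u)\neq t(z,v)$, so it is again an inversion. Hence the inversions with non-trivial labels form a compact set. The same argument in families shows that $\Delta$ is unchanged by homotopies through admissible maps.

Every homeomorphism of $F\times I$ that fixes $(F\times0)\cup(\partial F\times I)$ is isotopic to the identity through such homeomorphisms. This follows from \cite[Lemma 3.5]{Wal}, and is classical for the sphere. Any parametrization of a topological concordance $C$ therefore gives the same element $\Delta(C)$.

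A concordance from $F_0$ to $F_1$ identifies $A(F_0)$ with $A(F_1)$. If $F_0$ is $\pi_1$-negligible, the identification does not depend on the concordance. To see this, take a concordance from $F_0$ to itself and lift it to the universal cover of $X$. It joins a component $\widetilde F$ of the preimage of $F_0$ to a translate $g\widetilde F$, and acts on $A(F_0)$ through conjugation by $g$. Some lift of an immersed dual sphere meets $\widetilde F$ once and misses its other translates. Intersection numbers are preserved, so $g\in H$ and the action is trivial. We make these identifications without further comment.

\begin{lemma}\label{props}
\leavevmode
\begin{enumerate}[\upshape(a)]
\item $\Delta$ is invariant under topological isotopy, and it vanishes on the track of any topological isotopy of a surface.
\item $\Delta(C\cdot C')=\Delta(C)+\Delta(C')$ and $\Delta(\bar C)=-\overline{\Delta(C)}$.
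\item Every topological concordance between surfaces is homotopic rel boundary to a smooth concordance with the same Dax invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
An isotopy is a homotopy through admissible maps, and a level-preserving map has no inversions. This proves (a).

An inversion of $C\cdot C'$ lies in one of the two halves, which gives additivity. The inversions of $\bar C$ correspond to those of $C$ under $(z,u,v)\mapsto(z,1-v,1-u)$. This map reverses orientation and inverts labels. It also exchanges the two factors of $X\times X$, which preserves the co-orientation of the diagonal because $\dim X$ is even. This proves (b).

Daher and Powell \cite[Theorem A]{DP} show that a locally flat proper embedding of a compact $3$-manifold in a compact smooth $5$-manifold, smooth near the boundary, is homotopic rel boundary to a smooth embedding by an arbitrarily small homotopy. A small enough homotopy passes through admissible maps, so (c) follows.
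\end{proof}

\subsection{Self-referential surfaces}

The following construction is Gabai's \cite{G2}.

\begin{definition}\label{selfref}
Let $B\subset X-F$ be a $3$-ball. Let $\eta$ be an arc from $F$ to $\partial B$ whose interior misses $F\cup\partial B$ and crosses $B$ transversely once. Orient $B$ so that tubing $F$ to $\partial B$ along $\eta$ gives an oriented surface, and let $\epsilon=\pm1$ be the sign of the crossing. Let $g\in\pi$ be the loop that follows $\eta$ to $\partial B$, returns through $B$ to the crossing, and follows $\eta$ back to $F$.

The tubed surface is the \bit{self-referential surface} $F_{\epsilon g}$. Adding disjoint tubes of this kind gives $F_\omega$ for $\omega=\sum\epsilon_ig_i$. The \bit{self-referential concordance} $C_\omega$ from $F$ to $F_\omega$ has the balls as its $0$-handles and the tubes as its $1$-handles.
\end{definition}

The balls and arcs lie in a neighborhood of a graph, so a generic immersed sphere misses them. Hence $F_\omega$ is $\pi_1$-negligible whenever $F$ is. The next two formulas are proved in Section \ref{compute}.

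\begin{lemma}\label{realize}
With a suitable choice of overall sign in Definition \ref{delta}, $\Delta(C_\omega)=\omega$ for all $\omega$.
\end{lemma}

\begin{lemma}\label{trace}
If $C$ is described by a capped form with intersection matrix $\Omega$, then
\[
\Delta(C)=\kappa\sum_i\Omega_{ii}\in A(F_0),
\]
where $\kappa=\pm1$ is a universal sign.
\end{lemma}

\section{Modifying concordances}\label{modify}

Everything in this section is smooth, and holds for every fundamental group.

\begin{lemma}\label{normal}
A concordance $C$ starting at a $\pi_1$-negligible surface is smoothly isotopic to one described by a capped form with $n\geq2$.
\end{lemma}

\begin{proof}
Put the handles in order, and let $\hF$ be the middle level. We first trade away a $0$-handle $B$. Choose an arc $\eta$ from $F_0$ to $\partial B$ that misses the $1$-handles and whose interior misses $F_0$ and all the $0$-handles. Every homotopy class of paths in $X$ between its endpoints contains such an arc. We may therefore choose $\eta$ homotopic rel endpoints to a path in the connected surface $\hF$.

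By Lemma \ref{middle}, $\eta$ is homotopic to a push-off of that path in the complement of $\hF$. Homotopic arcs in a $4$-manifold are isotopic. So $\eta$ is isotopic to a small trivial arc, with its endpoints sliding on $\hF$, and the oriented tube along $\eta$ is a trivial one. By (H3) we can insert, at the middle level, a $1$-handle with core $\eta$ followed by a cancelling $2$-handle.

The new $1$-handle is disjoint from the old ones, so it can be attached before them. There it cancels $B$, since $\eta$ meets $B$ only in an endpoint. Repeating this removes all the $0$-handles. The same argument upside down removes the $3$-handles, and creates no new $0$-handles.

Now $\hF$ is a Heegaard surface for $C\cong F_0\times I$ that separates the two ends. By the Reidemeister--Singer theorem, after stabilizing it becomes isotopic in $C$ to a stabilization of $F_0\times\frac12$. After isotopies and handle slides, the boundaries of the cocores $V_i$ and the cores $W_j$ then satisfy conditions (1) and (2) of Definition \ref{capped}.

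Each of these operations can be performed in $X\times I$. A stabilization is realized by (H3), and an isotopy of curves by (H2). To slide $W_i$ over $W_j$, attach $W_j$ first and apply (H2) to $W_i$. This replaces $W_i$ by its band sum with a parallel copy of $W_j$. Slides among the $V_i$ are realized in the same way. Finally, stabilize until $n\ge2$ and make the caps transverse.
\end{proof}

The next lemma is the main step. Its first move is where the linking spheres do the work usually done by a dual sphere.

\begin{lemma}\label{moves}
Let $(\hF,V,W)$ be a capped form with $\hF/V$ $\pi_1$-negligible. Each of the following changes can be made to $\Omega$ without changing the smooth isotopy class of the concordance.
\begin{enumerate}[\upshape(i)]
\item For $i\neq j$, add any element of $\Z[\pi]$ to $\Omega_{ij}$, leaving all other entries fixed.
\item Add any integer to $\Omega_{ii}$, leaving all other entries fixed.
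\item For $i\ne j$, $x\in\Z[\pi]$ and $h\in H$, add $x$ to $\Omega_{ii}$ and subtract $h^{-1}xh$ from $\Omega_{jj}$, leaving the other diagonal entries fixed. Off-diagonal entries may change.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Tube $W_j$ to $S(W_i)$ along an arc whose interior misses $\hF$, the caps and the ball $B(W_i)$. This gives a new embedded cap $W_j'$, disjoint from the other $W_k$. By \eqref{dual}, the entry $\Omega_{ij}$ changes by $\pm g$ and no other entry changes. Every sign and every $g\in\pi$ arises from some choice of tube.

To see that the concordance is unchanged, use (H1) to attach the handle $W_i$ before the other $2$-handles. The ball $B(W_i)$ is disjoint from the resulting level surface $\hF/W_i$ and from the remaining caps of $W$. In that level, $W_j'$ is isotopic to $W_j$ across the ball, so (H2) applies.

(ii) Rotate the normal planes of $\hF$ through an angle that equals $\pm2\pi$ very close to $p_i$ and tapers to $0$ outside a small neighborhood of $p_i$. This is an isotopy of $X$ fixing $\hF$. Apply it to $W_i$ alone. The collar of $W_i$ now winds once around $\hF$ near $p_i$, so it crosses the collar of $V_i$ once. The new intersection point has trivial loop, and either sign can be achieved.

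(iii) Choose an embedded arc $\gamma\subset\hF$ from $T_i$ to $T_j$ whose interior misses all the $T_k$. Together with the whiskers of $p_i$ and $p_j$, it determines an element of $H$. Every element arises in this way, since the self-crossings of an immersed arc can be pushed over the end $T_j$, and $\pi_1(T_j)\to\pi$ is trivial. Choose $\gamma$ to realize $h$.

Let $T$ be a neighborhood of $T_i\cup\gamma\cup T_j$ in $\hF$, and note that $\pi_1(T)\to\pi$ is trivial. For the moment, use as the whisker of $p_j$ that of $p_i$ followed by a path in $T$. By (i) we can arrange that $\Omega_{ij}=x$.

Slide $W_i$ over $W_j$ inside $T$ to obtain $W_i'=W_i+W_j$. The curve $\partial W_i'$ crosses each of $\partial V_i$ and $\partial V_j$ once. Next slide $V_j$ over $V_i$ along a subarc of $\partial W_i'$ joining these two crossings, to obtain $V_j'=V_j-V_i$. This removes the crossing with $\partial V_j$, so we again have a capped form.

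The new intersection points are parallel copies of old ones, together with points near $T$ that involve the bands. The latter have trivial loops. Modulo integers, therefore,
\[
\lambda(V_i,W_i')=\Omega_{ii}+\Omega_{ij},\qquad \lambda(V_j',W_j)=\Omega_{jj}-\Omega_{ij}.
\]
Correct the integers using (ii). Restoring the whisker of $p_j$ conjugates its entry by $h$, and gives the stated change.
\end{proof}

\begin{corollary}\label{zero}
A concordance $C$ that starts at a $\pi_1$-negligible surface and has $\Delta(C)=0$ is smoothly isotopic to one described by a capped form with $\Omega=0$.
\end{corollary}

\begin{proof}
Start with the capped form given by Lemma \ref{normal}. Using move (iii) with $h=1$, transfer all the diagonal entries to $\Omega_{11}$. By Lemma \ref{trace}, this entry vanishes in $A(F_0)$. It is thus an integer plus a sum of terms $x-h^{-1}xh$ with $h\in H$.

Each such term is removed by two applications of (iii): transfer $x$ to $\Omega_{22}$ using $h$, and transfer the result back using $1$. Remove the integer by (ii). Finally, clear the off-diagonal entries by (i).
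\end{proof}

\section{Converting concordances to isotopies}\label{convert}

We use the disk embedding theorem in the following form.

\begin{theorem}[{\cite[Theorem 5.1A]{FQ}, \cite[Theorem A]{PRT}}]\label{det}
Let $M$ be a connected $4$-manifold with good fundamental group. Let $U_1,\dots,U_m$ be properly immersed disks in $M$ with disjointly embedded boundaries. Suppose that there are framed immersed spheres $R_1,\dots,R_m$ with $\lambda(U_k,R_l)=\delta_{kl}$ and $\lambda(R_k,R_l)=0$ for all $k,l$, and with vanishing self-intersection numbers. Then there are disjoint locally flat disks in $M$ with the same framed boundaries as the $U_k$.
\end{theorem}

\begin{lemma}\label{whitney}
Suppose that $\pi$ is good. Let $(\hF,V,W)$ be a capped form with $\Omega=0$, and suppose that both $\hF/V$ and $\hF/W$ are $\pi_1$-negligible. Then there is a topological isotopy $\phi_s$ of $X$, fixed near $\hF$, such that $\phi_1(W)$ meets $V$ only in the points $p_i$.
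\end{lemma}

\begin{proof}
Let $Z$ be the exterior of $\hF$. It has fundamental group $\pi$ by Lemma \ref{middle}. We regard the caps as properly embedded disks in $Z$ with disjoint boundaries.

The union of $\hF$ and the thickened caps $V$ is the union of $\hF/V$ and some thickened arcs. Removing arcs does not change the fundamental group, so $\pi_1(Z-V)\cong\pi$. In the same way $\pi_1(Z-W)\cong\pi$.

\smallskip\noindent\emph{Step 1: making $V\cup W$ $\pi_1$-negligible.}
Let $N$ be the kernel of $\pi_1(Z-(V\cup W))\to\pi$. By the previous paragraph, $N$ is the normal closure of the meridians of $V$, and it is also the normal closure of the meridians of $W$.

The group $H_1(N)$ is the cokernel of the map $\pi_2(Z)\to\Z[\pi]^{2n}$ given by intersection numbers with the $2n$ caps. By \eqref{dual} and its counterpart for the $S(V_i)$, this map is onto. So $N=[N,N]$. It follows that $N$ is normally generated by commutators $[a,b]$, where $a$ is conjugate to a meridian of $V$ and $b$ is conjugate to a meridian of $W$. Finitely many of these suffice, since $N$ is normally generated by finitely many meridians.

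A finger move of $W$ through $V$ along a suitable arc kills any one such commutator \cite[\S1.5]{FQ}. It is an isotopy of $W$, and it does not change $\Omega$. After finitely many finger moves, then, the exterior $M$ of $V\cup W$ in $Z$ has fundamental group $\pi$.

\smallskip\noindent\emph{Step 2: framed dual spheres.}
Each $V_i$ now has an immersed sphere $V_i^\perp$ that meets $V\cup W$ in just one point, lying on $V_i$. For suitable orientations and whiskers, $V_i^\perp$ and $S(W_i)$ have the same intersection numbers with all the caps. Their difference therefore comes from $H_2(M;\Z[\pi])=\pi_2(M)$.

Adding this difference to $V_i^\perp$, we may assume that $V_i^\perp$ is homotopic to $S(W_i)$ in $Z$. Its normal Euler number is then even, and cusp homotopies make it zero. In the same way we obtain framed spheres $W_i^\perp$.

\smallskip\noindent\emph{Step 3: Whitney disks.}
Since $\Omega=0$, the points of $V\cap W$ can be paired by disjoint Whitney circles that are null-homotopic in $Z$. Their push-offs bound immersed disks $U_k$ in $M$. Correct the framing of each $U_k$ by boundary twists, and remove the resulting intersections with $V$ by tubing into the framed spheres $V_i^\perp$.

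Consider the Clifford torus at one of the two points paired by $U_k$. It meets $U_k$ once and misses the other $U_l$. Its two standard curves bound framed immersed disks in $M$, namely punctured copies of some $V_i^\perp$ and some $W_j^\perp$. Symmetric surgery along these disks gives a framed immersed sphere $R_k\subset M$.

Each of the two disks is used twice, with opposite orientations, and both standard curves are null-homotopic in $M$. So all intersections that involve the disks cancel in $\Z[\pi]$. The $R_k$ therefore satisfy the hypotheses of Theorem \ref{det}, exactly as in the proof of the $s$-cobordism theorem \cite[\S7.1]{FQ}.

Theorem \ref{det} now gives disjoint, framed, locally flat Whitney disks whose interiors miss $V\cup W$. Whitney moves of $W$ along them remove all the intersections in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $C$ is topologically isotopic to a product, then $\Delta(C)=0$ by Lemma \ref{props}(a).

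Conversely, suppose that $\Delta(C)=0$. By Corollary \ref{zero}, we may assume that $C$ is described by a capped form $(\hF,V,W)$ with $\Omega=0$. Let $\phi_s$ be the isotopy from Lemma \ref{whitney}. Apply $\phi_s$ in all levels above height $0.6$, and taper it to the identity between heights $0.6$ and $0.4$. Since $\phi_s$ is fixed near $\hF$, this is a topological isotopy from $C$ to the concordance described by $(\hF,V,\phi_1(W))$.

A thin neighborhood $O$ of $\hF\cup V\cup\phi_1(W)$ has a smooth structure in which all three pieces are smooth. To obtain it, use the given structure near $\hF\cup V$, and its image under $\phi_1$ near $\phi_1(W)$. The two agree on the overlap, which lies near $\hF$.

Shrink the handles into $O$. By (H3) they cancel in pairs, through a compactly supported isotopy of $O\times I$. Hence $C$ is topologically isotopic to a product.
\end{proof}

\section{Self-referential surfaces and the classification}\label{selfsec}

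\begin{proof}[Proof of Theorem \ref{class}]
By Lemma \ref{props}(c), the set $T(F)$ is the same whether we use smooth or topological concordances. It is closed under addition by Lemma \ref{props}(b). It contains $\Delta(C_\omega\cdot\bar C_\omega)=\omega-\bar\omega$ for every $\omega$. If $\tau=\Delta(K)$ lies in $T(F)$, then so does
\[
-\tau=\Delta(\bar K)+(\bar\tau-\tau).
\]
Thus $T(F)$ is a subgroup, and $\omega\equiv\bar\omega$ modulo $T(F)$.

Let $C$ and $C'$ be concordances from $F$ to $\pi_1$-negligible surfaces $F_1$ and $F_1'$. Suppose first that $F_1$ and $F_1'$ are topologically isotopic, and let $J$ be the track of an isotopy. Then $C\cdot J\cdot\bar C'$ runs from $F$ to itself and has invariant $\Delta(C)-\overline{\Delta(C')}$. So $\Delta(C)\equiv\Delta(C')$ modulo $T(F)$.

Conversely, suppose that this congruence holds. Choose a concordance $K$ from $F$ to itself with $\Delta(K)=\overline{\Delta(C)}-\Delta(C')$. Then $\bar C\cdot K\cdot C'$ is a concordance from $F_1$ to $F_1'$ with vanishing Dax invariant. By Theorem \ref{main}, the two surfaces are topologically isotopic.

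So $F_1\mapsto\Delta(C)$ is a well-defined injection from the set of isotopy classes to $A(F)/T(F)$. By Lemma \ref{realize} it sends $F_\omega$ to $\omega$, and so it is a bijection with the stated inverse.
\end{proof}

In particular, $F_g$ and $F_{g^{-1}}$ are topologically isotopic. For disks with a dual, the smooth version of this fact is Schwartz's answer \cite[Lemma 0.1]{Sch} to a question of Gabai.

We turn to disks, for which $A(D)=\Z[\pi\setminus1]$. A homotopy $h$ rel boundary between embedded disks has a Dax invariant $\dax(h)\in\Z[\pi\setminus1]$ \cite{G2,KT}. It is additive, depends only on the homotopy class of $h$ rel boundary, and vanishes on topological isotopies \cite[\S\S2--3]{Cha}. Its class modulo $\dax(\pi_3(X))$ is $\Dax(D_0,D_1)$. The Freedman--Quinn invariant $\fq(D_0,D_1)$ vanishes whenever $\Dax(D_0,D_1)$ does \cite{KT}.

\begin{lemma}\label{compare}
Suppose that $\pi$ is good. If $C$ is a concordance between $\pi_1$-negligible disks and $h$ is its projection to $X$, then $\dax(h)=\Delta(C)+\overline{\Delta(C)}$.
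\end{lemma}

\begin{proof}
For $C=C_\omega$ this is Gabai's computation \cite[Theorem 4.9]{G2}; see also \cite[Example 5.4]{Sch}. That computation uses no dual. It takes place in a neighborhood of the disk, balls and arcs, and this neighborhood is a $1$-handlebody, so all homotopies within it give the same value.

In general, put $\omega=\overline{\Delta(C)}$. Then $\bar C\cdot C_\omega$ has vanishing Dax invariant. By Theorem \ref{main}, its projection is homotopic rel boundary to a topological isotopy. Hence $-\dax(h)+(\omega+\bar\omega)=0$.
\end{proof}

To pass from homotopy to concordance, we quote the following case of \cite[Theorem 10.5A]{FQ}, as corrected by Stong \cite{Stong}. The framed sphere in the statement ensures that $D_0$ is not spherically characteristic, so that Stong's additional obstruction does not arise.

\begin{theorem}[Freedman--Quinn, Stong]\label{fqs}
Suppose that $\pi$ is good. Let $D_0$ and $D_1$ be $\pi_1$-negligible disks that are homotopic rel boundary, with $\fq(D_0,D_1)=0$. If some immersed sphere with trivial normal bundle meets $D_0$ transversely in one point, then $D_0$ and $D_1$ are topologically concordant.
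\end{theorem}

\begin{proof}[Proof of Corollary \ref{disks}]
(i) A topological isotopy is a homotopy with $\dax=0$, and its track can be made a smooth concordance by Lemma \ref{props}(c). Conversely, suppose that the projection of a concordance $C$ has $\dax=0$. By Lemma \ref{compare}, $\Delta(C)+\overline{\Delta(C)}=0$ in $\Z[\pi\setminus 1]$. Comparing coefficients shows that $\Delta(C)=x-\bar x$ for some $x$. So $\Delta(C)\in T(D_0)$, and Theorem \ref{class} applies.

(ii) Theorem \ref{fqs} and Lemma \ref{props}(c) give a concordance $C$ from $D_0$ to $D_1$. Take $\omega=\Delta(C)$, and apply Theorem \ref{class} and Lemma \ref{compare}.

(iii) If $\Dax(D_0,D_1)=0$, then $\fq(D_0,D_1)=0$, so the disks are concordant. Since $\dax(\pi_3(X))=0$, every homotopy between them has $\dax=0$. Now apply (i). The converse is immediate from (i).
\end{proof}

\begin{example}
Let $X$ be the boundary connected sum of $S^1\times B^3$ with the $0$-trace of a knot $K$, and let $D$ be the cocore of the $2$-handle. The core and a null-homotopy of $K$ form a framed immersed dual to $D$.

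The equivariant intersection form of $X$ vanishes, so $\dax$ vanishes on Whitehead products \cite[\S1.1]{KT}. Since $X\simeq S^1\vee S^2$, twice any element of $\pi_3(X)$ is a sum of Whitehead products. Hence $\dax(\pi_3(X))=0$. Also $\fq$ vanishes, because $\pi=\langle t\rangle$ has no $2$-torsion. By Corollary \ref{disks}, the Dax invariant is a bijection from the topological isotopy classes of $\pi_1$-negligible disks homotopic to $D$ onto
\[
\bigoplus_{k>0}\Z\,(t^k+t^{-k}).
\]

If $K$ is slice, then $D$ has an embedded dual. No dual is $\pi_1$-negligible, however, since the intersection form vanishes. If $K$ is the trefoil, then $D$ has no embedded dual at all, since one would give a slice disk for $K$.
\end{example}

Corollary \ref{disks} reduces the smooth form of Schwartz's question, for good groups, to a question about exotic behavior.

\begin{question}\label{q}
Are topologically isotopic surfaces with a common dual in the interior of $X$ always smoothly isotopic?
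\end{question}

\section{Computing the Dax invariant}\label{compute}

It remains to prove Lemmas \ref{realize} and \ref{trace}. Since $\Delta$ is a topological isotopy invariant, we may work with the piecewise smooth concordances described by the handles.

Fix a parametrization $C\cong F_0\times I$, and write $f$ and $t$ for the projections of $C$ to $X$ and $I$. In $C\times C$, consider
\[
P=\big\{\big((z,u),(z,v)\big):u<v\big\}
\qquad\text{and}\qquad
K=\{(a,b): f(a)=f(b),\ t(a)>t(b)\}.
\]
The inversions are the points of $P\cap K$. Wherever $f\times f$ is transverse to the diagonal of $X\times X$, the set $K$ is an oriented surface. There the count in Definition \ref{delta} is, up to a universal sign, the intersection number $P\cdot K$ in $C\times C$.

Suppose that a component $K_0$ of $K$ is a disk with boundary in $(F_1\times C)\cup(C\times F_0)$. Then $P\cdot K_0$ is unchanged by homotopies of $K_0$ that keep this boundary condition and avoid the boundary of $P$. That boundary is contained in the union of the diagonal, $F_0\times C$, $C\times F_1$ and the part lying over $\partial F_0$.

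In both proofs, $C$ is vertical outside some disjoint $3$-balls. We choose the parametrization to be the vertical one outside the balls, and to identify each ball with $D^2\times I$. The two points of an inversion then lie in the same ball. Its label can be computed from any path between them in that ball. In particular, pairs joined by a vertical segment in $C$ have trivial label and can be ignored.

\begin{proof}[Proof of Lemma \ref{realize}]
By additivity it is enough to treat one tube, with ball $B$ and arc $\eta$. The $1$-handle $\eta\times D^2$ meets the interior of $B$ transversely in $X$, along a small cocore disk $\delta$. Let $\hat\delta\subset C$ be the copy of $\delta$ in the $1$-handle, extended vertically along its boundary up to $F_1$.

Apart from vertical pairs, $K$ is a single disk $K_0$. It consists of the pairs $(a,b)$ with $a\in\hat\delta$ and with $b$ the point of the $0$-handle that has the same projection to $X$. Shrinking $\delta$ inside the $0$-handle to a point $b_0$ homotopes $K_0$ to $\hat\delta\times\{b_0\}$.

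The intersection number of $P$ with $\hat\delta\times\{b_0\}$ is that of $\hat\delta$ with the segment of the product structure that runs from $F_0$ up to $b_0$. This number is $\pm1$, because $\hat\delta$ separates $b_0$ from $F_0$ in $C$.

A path in $C$ from $\hat\delta$ to $b_0$ runs along the tube to $\partial B$ and then into $B$, so the label is $g$. The orientation of $K_0$ changes with the sign $\epsilon$ of the crossing. Thus $\Delta(C_{\epsilon g})$ is $\epsilon g$ times a universal sign, and we normalize that sign to be $+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{trace}]
Let $Q_i\subset C$ be the union of $T_i\times[\frac13,\frac23]$, the two handles $V_i$ and $W_i$, and the vertical pieces below and above them. Since $\partial V_i$ and $\partial W_i$ cross once, $Q_i$ is a $3$-ball, and $T_i$ is its standard genus one Heegaard surface. Parametrize all the $Q_i$ by one oriented model.

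Let $\beta_i\subset Q_i$ be the core of the $1$-handle, extended vertically down to $F_0$. Let $\alpha_i\subset Q_i$ be the cocore of the $2$-handle, extended vertically up to $F_1$. In the model $D^2\times I$, the arc $\beta_i$ is an unknotted arch standing on the bottom. The arc $\alpha_i$ hangs from the top and passes once through this arch.

Apart from vertical pairs, $K$ has one component for each interior point $q\in V_i\cap W_j$. This component is a square, parametrized by the thicknesses of the two handles together with their vertical extensions. The map $f\times f$ is transverse to the diagonal along it, because $V_i$ and $W_j$ are transverse.

If $i\ne j$, the square lies in $Q_j\times Q_i$ and so misses $P$. Suppose that $i=j$. Slide $q$ to the center of $W_i$ in the first coordinate, and to the center of $V_i$ in the second. This homotopes the square to $\alpha_i\times\beta_i$. During the homotopy the first coordinate stays above the middle level and the second stays below it, so the boundary of $P$ is avoided. The orientation of the square is that of $\alpha_i\times\beta_i$, multiplied by the sign of $q$ and by a universal sign.

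The number $P\cdot(\alpha_i\times\beta_i)$ is the signed count of the crossings of $\alpha_i$ under $\beta_i$ in the projection $D^2\times I\to D^2$. There is exactly one such crossing. Its sign is the same for every $i$, because $\partial V_i\cdot\partial W_i=+1$.

Finally, a path in $Q_i$ from the first coordinate to the second projects to a loop running from $q$ along $W_i$ to $p_i$, and back to $q$ along $V_i$. Based at $p_i$, this is the loop that $q$ contributes to $\Omega_{ii}$. Summing over all $q$ gives $\Delta(C)=\kappa\sum_i\Omega_{ii}$.
\end{proof}

\end{document}
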